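\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\hnm}{\mathfrak h_{\mathrm{nm}}}
\newcommand{\geu}{g_{\mathrm{eu}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
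\DeclareMathOperator{\Index}{Index}

\title[Singular curves and generic regularity]{Singular curves and generic regularity of min-max minimal hypersurfaces in dimension nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a dense set of smooth metrics, every closed $9$-manifold contains a closed embedded minimal hypersurface with at most one singular point. No assumption is made on curvature or topology. Nine is the first dimension in which min-max theory allows non-isolated singularities.

The main ingredient is local. For a generic metric in dimension $9$, every locally stable minimal hypersurface has totally disconnected singular set. In every dimension $n+1\geq 9$, the singular set generically contains no submanifold of the largest possible dimension $n-7$.
\end{abstract}

\maketitle

\section*{Introduction}

By Almgren--Pitts theory \cite{Pitts} and the work of Schoen--Simon \cite{SS}, every closed Riemannian manifold $M^{n+1}$, $n\geq2$, contains a closed minimal hypersurface whose singular set has dimension at most $n-7$. One expects a small change of the metric to remove the singular set. In dimension $8$, Chodosh--Liokumovich--Spolaor \cite{CLS} removed all singular points but one, and Li--Wang \cite{LW1,LW2} removed the last one. These arguments depend on the singular points being isolated.

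In dimension $9$ the singular set may contain curves, and it may be any closed subset of a line \cite{Sim23}. Our first result is that the theorem of \cite{CLS} holds nevertheless. We write $\Met(M)$ for the space of smooth metrics with the $C^\infty$ topology.

\begin{theorem}[One singular point in dimension $9$]\label{t:one}
Let $M^9$ be a closed smooth manifold. For a dense set of $g\in\Met(M)$, there is a closed embedded minimal hypersurface in $(M,g)$ that is smooth except at possibly one point.
\end{theorem}

The second result concerns all stable hypersurfaces, whether or not they are closed and however they were constructed.

\begin{theorem}[Generic absence of singular curves]\label{t:curves}
Let $M^9$ be a closed smooth manifold. There is a residual set $\cG\subset\Met(M)$ with the following property. If $g\in\cG$, $U\subset M$ is open, and $\Sigma$ is a locally stable minimal hypersurface in $(U,g)$, then $\Sing\Sigma$ is totally disconnected.
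\end{theorem}

This applies to every minimal hypersurface of finite index. It also applies to the interior of every area-minimizing hypersurface, with arbitrary boundary. The closest earlier results are the following.
\begin{itemize}
\item Area minimizers are smooth for generic boundaries, or in homology for generic metrics, in dimension $8$ by Hardt--Simon \cite{HS} and Smale \cite{Smale}, in dimensions $9$ and $10$ by Chodosh--Mantoulidis--Schulze \cite{CMS}, and in dimension $11$ by the same authors with Wang \cite{CMSW}. These proofs use families of pairwise disjoint minimizers.
\item Li--Wang \cite{LW2} proved that all closed locally stable minimal hypersurfaces are smooth for generic metrics in dimension $8$. Carlotto--Li--Wang \cite{CLW} treated closed minimal submanifolds all of whose singularities are isolated, with regular tangent cones.
\item In dimensions $9$ and higher, the perturbations in \cite{CLS} and in Bellettini--Marshall-Stevens \cite{BMS} remove singular points with regular tangent cones. They do not affect the rest of the singular set.
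\end{itemize}
To our knowledge, no earlier generic result restricts the non-isolated singularities of general stable hypersurfaces. Our argument gives such a restriction in all dimensions.

\begin{theorem}[Generic absence of top-dimensional singular submanifolds]\label{t:all}
Let $M^{n+1}$ be a closed smooth manifold, $n\geq8$. There is a residual set $\cG\subset\Met(M)$ such that, for $g\in\cG$, no locally stable minimal hypersurface in an open subset of $(M,g)$ has a singular set containing a nonempty $(n-7)$-dimensional $C^1$ submanifold.
\end{theorem}

\subsection{Detailed description of results}
Theorems \ref{t:curves} and \ref{t:all} come from a statement in a Euclidean ball. An \emph{$(\eta,\Lambda)$-edge} is a stationary varifold together with a closed set $K$ near a plane of dimension $n-7$. At every point of $K$ and every scale, the varifold is required to be $\eta$-close to a cylinder $C\times\RR^{n-7}$, and $K$ to its axis. Here $C\subset\RR^8$ is a nonflat stable cone of density at most $\Lambda$. See Definition \ref{d:edge}.

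\begin{theorem}[Edges do not persist]\label{t:edge}
For $n\geq8$ and $\Lambda>1$ there is $\eta>0$ with the following property. For every smooth metric $g$ on $\overline B_6\subset\RR^{n+1}$ there are functions $f\in C_c^\infty(B_1)$, arbitrarily small in $C^\infty$, such that $e^{2f}g$ admits no $(\eta,\Lambda)$-edge.
\end{theorem}

No boundary condition is imposed, so this is a local non-solvability result. We do not assume that the cones are minimizing, strictly stable or integrable, or that tangent cones are unique.

\begin{remark}
We do not remove the last point in Theorem \ref{t:one}, so the generic existence of a smooth minimal hypersurface in dimension $9$ is not settled here. Our smoothing procedure (Proposition \ref{p:smooth}) works up to dimension $11$. Theorem \ref{t:one} would therefore hold in dimensions $10$ and $11$ if Theorem \ref{t:curves} were known there.
\end{remark}

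\subsection{Overview of the proof}
A small bump in the metric, placed next to an edge, excites the Jacobi field of the cone that blows up fastest at the axis. An edge has no gaps, so it cannot accommodate this field. Something must cancel it, and we show that the cancellation is visible away from the bumps. More precisely, if two metrics that differ by such bumps both admit edges, then the two hypersurfaces differ by a polynomial amount in a region that the bumps do not reach (Proposition \ref{p:compare}).

We then count. There are polynomially many independent places for a bump along the edge. Away from the bumps the hypersurfaces satisfy uniform estimates of all orders, so they carry much less information. By the pigeonhole principle, one of the perturbed metrics has no edge.

The use of a no-gap condition to control growth at the axis is due to Simon \cite{Sim93}. The role of the gap between the first two growth rates of Jacobi fields comes from \cite{LW2}. The counting is a metric entropy argument in the sense of \cite{KT}, like the one used by Mandache \cite{Man} for the Calder\'on problem.

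For Theorem \ref{t:one}, we start from the min-max hypersurface of \cite{CLS}, which is homotopy minimizing to one side near every point but one. This property only holds in small balls. A smoothing inside a ball cannot be glued back by a $C^\infty$-small change of metric if singular points lie on the boundary of the ball. Theorem \ref{t:curves} resolves this difficulty: it lets us enclose the singular set in small disjoint domains whose boundaries are regular. In each domain we build a family of disjoint local minimizers, apply \cite{CMSW} to find a smooth one, and glue it in.

\subsection{Organization of the paper}
Section \ref{s:prelim} states the results we quote and proves a Liouville theorem. Section \ref{s:edges} introduces edges and finds them inside singular sets. Section \ref{s:compare} proves Theorem \ref{t:edge}. Section \ref{s:final} proves Theorems \ref{t:one}, \ref{t:curves} and \ref{t:all}.

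\section{Geometric preliminaries}\label{s:prelim}

\subsection{Notations}
Throughout, $n\geq8$ and $k=n-7$. A \emph{minimal hypersurface} in $(U,g)$ is a relatively closed set $\Sigma$ of locally finite area with two properties. First, $\Sigma$ is the closure of its smooth embedded part $\Reg\Sigma$, and $\Sing\Sigma=\Sigma\setminus\Reg\Sigma$ has Hausdorff dimension at most $n-7$. Second, the multiplicity one varifold $|\Sigma|$ is stationary. Stability and index refer to $\Reg\Sigma$.

We call $\Sigma$ \emph{locally stable} if it is stable near each point. Finite index implies local stability, since otherwise there would be infinitely many disjoint unstable annuli around some singular point.

We write $H=\operatorname{div}\nu$ for the mean curvature, so that
\begin{equation}\label{e:conf}
H_{e^{2f}g}=e^{-f}(H_g+n\,\partial_\nu f).
\end{equation}
We use freely the monotonicity formula, the constancy theorem, Allard's compactness and regularity theorems \cite{All}, and the regularity theory of perimeter minimizers.

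\subsection{Results from the literature}

\begin{theorem}[Schoen--Simon \cite{SS}]\label{t:SS}
Let $\Sigma_j$ be stable minimal hypersurfaces in $(U,g_j)$ with locally bounded area, where $g_j\to g$ smoothly. A subsequence converges to a stationary integral varifold supported on a stable minimal hypersurface. Near regular points of the support the convergence is smooth and graphical, possibly with several sheets.
\end{theorem}

\begin{theorem}[Ilmanen {\cite[Theorems A and B]{Ilm}}]\label{t:Ilm}
\begin{enumerate}
\item If the supports of two stationary integral $n$-varifolds in an $(n+1)$-manifold meet in a set of zero $\cH^{n-2}$ measure, then they are disjoint.
\item A tangent cone of a stable minimal hypersurface, with connected regular part, has multiplicity one.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4 and Corollary 1.6]{CMSW}}]\label{t:CMSW}
Let $N$ be a Riemannian manifold without boundary, with $8\leq\dim N\leq 11$. Let $(S_t)_{t\in(t_0,t_1)}$ be pairwise disjoint minimizing boundaries in $N$ with $\bigcup_t\Sing S_t\Subset N$. If the function equal to $t$ on $S_t$ is Lipschitz on $\bigcup_tS_t$, then $S_t$ is smooth for almost every $t$.
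\end{theorem}

Let $\Omega$ be a set of finite perimeter in a small ball $B$. An \emph{inner homotopy} is a decreasing, $L^1$-continuous family $(\Omega_s)_{s\in[0,1]}$ with $\Omega_0=\Omega$ and $\Omega\setminus\Omega_1\Subset B$. We call $\Omega$ \emph{inner homotopy minimizing} if every inner homotopy with $\Per(\Omega_s)\leq\Per(\Omega)$ for all $s$ has $\Per(\Omega_1)=\Per(\Omega)$.

In a small ball, a minimal hypersurface $\Sigma$ is the common boundary of two complementary sets. Following \cite{CLS}, let $\hnm(\Sigma)$ be the set of $p\in\Sigma$ such that, for all small $r$, neither set is inner homotopy minimizing in $B_r(p)$.

\begin{theorem}[{\cite[Theorem 0.4]{CLS}}]\label{t:CLS}
Every closed $(M^{n+1},g)$ contains a closed minimal hypersurface $\Sigma$ with $\cH^0(\hnm(\Sigma))+\Index(\Sigma)\leq1$.
\end{theorem}

\begin{lemma}[Interpolation {\cite[Lemma 1.12]{CLS}}]\label{l:interp}
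Given $L,\eps>0$ there is $\delta>0$ with the following property. If $E\subset F$ have perimeter at most $L$ and $|F\setminus E|\leq\delta$, then they are joined by a nested $L^1$-continuous family with perimeter at most $\max\{\Per(E),\Per(F)\}+\eps$.
\end{lemma}

\subsection{Cylinders and a Liouville theorem}
Let $\cC_\Lambda$ be the set of cylinders $\bC=C\times P\subset\RR^{n+1}$, where $P$ is a $k$-dimensional subspace, called the \emph{axis}, and $C\subset P^\perp\cong\RR^8$ is a nonflat stable minimal cone of density at most $\Lambda$. The link $\Gamma\subset S^7$ of $C$ is smooth and two-sided, and it is connected by Frankel's theorem.

The set $\cC_\Lambda$ is compact under smooth convergence of links and axes. Indeed, Theorem \ref{t:SS} gives smooth subsequential convergence of links. There is only one sheet, because the sheets are ordered and the links are connected. The limit is nonflat, because the cones are singular at the origin.

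Let $\mu_1<\mu_2\leq\cdots$ be the eigenvalues of $-(\Delta_\Gamma+|A_\Gamma|^2)$, with orthonormal eigenfunctions $\psi_i$ and $\psi_1>0$. Stability and nonflatness give $-25/4\leq\mu_1<0$. Let $\gamma\in[-5/2,0)$ solve $\gamma(\gamma+5)=\mu_1$. By compactness we can fix $\kappa=\kappa(\Lambda)\in(0,1)$ so that $\sigma=\sigma(\bC):=\gamma+\kappa$ satisfies
\begin{equation}\label{e:sigma}
-\tfrac52<\sigma<0,\qquad \sigma(\sigma+5)<\mu_2\qquad\text{for all }\bC\in\cC_\Lambda.
\end{equation}
The function $\sigma$ is continuous on $\cC_\Lambda$. With $r=\dist(\cdot,P)$ and $y\in P$, the Jacobi operator of $\bC$ is
\[
\cL_\bC=\partial_r^2+\frac6r\partial_r+\frac1{r^2}(\Delta_\Gamma+|A_\Gamma|^2)+\Delta_y.
\]

\begin{lemma}[Liouville theorem]\label{l:liouville}
Let $\bC\in\cC_\Lambda$. Suppose that $\cL_\bC v=F$ and $|v|\leq Cr^\sigma$ on $\bC\setminus P$, where $F\in C_c^\infty(\bC\setminus P)$ does not change sign. Then $F=0$ and $v=0$.
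\end{lemma}

\begin{proof}
Let $v_i(r,y)=\int_\Gamma v\psi_i$. The function $w=r^{-\gamma}v_1$ satisfies
\[
\partial_r^2w+\frac br\partial_rw+\Delta_yw=G,\qquad b=6+2\gamma\geq1,\qquad G=r^{-\gamma}\int_\Gamma F\psi_1.
\]
Also $|w|\leq Cr^\kappa$, and $|\nabla w|\leq Cr^{\kappa-1}$ by interior estimates.

For $p\in P$, the function $\Phi_p=(r^2+|y-p|^2)^{-(b+k-1)/2}$ solves the homogeneous equation in $\{r>0\}$. Apply Green's identity to $w$ and $\Phi=\Phi_p-\Phi_{p'}$, with the measure $r^b\,dr\,dy$, on $\{r>s,\ r^2+|y|^2<L^2\}$. On the outer boundary $|\Phi|+L|\nabla\Phi|\leq CL^{-b-k}$, so its contribution is $O(L^{\kappa-1})$. On $\{r=s\}$ we have
\[
\int|\partial_r\Phi|\,dy\leq Cs^{-b},\qquad \int|\Phi|\,dy\leq Cs^{1-b}(1+|\log s|),
\]
so its contribution is $O(s^\kappa(1+|\log s|))$. Letting $L\to\infty$ and $s\to0$ gives $\int G\Phi\,r^b=0$. Letting $|p'|\to\infty$ gives $\int G\Phi_p\,r^b=0$. Since $F$ has a sign and $\psi_1,\Phi_p>0$, it follows that $F=0$.

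For $e\in P$, the difference $w(r,y+e)-w(r,y)$ is now a solution of the homogeneous equation. It is bounded by $C\min\{r^\kappa,|e|r^{\kappa-1}\}$, so it tends to zero as $r\to0$ and as $r\to\infty$, uniformly in $y$. If it were nonzero, a limit of its translates in $y$ would attain a nonzero extremum, contrary to the strong maximum principle. Hence $w=w(r)$ and $r^bw'$ is constant. Since $b\geq1$ and $w\to0$ as $r\to0$, we get $w=0$.

For $i\geq2$, the bounded function $h=r^{-\sigma}v_i$ satisfies
\[
r^2(\partial_r^2h+\Delta_yh)+(6+2\sigma)r\,\partial_rh=(\mu_i-\sigma(\sigma+5))h.
\]
This equation is invariant under dilations and translations in $y$. If $h\neq0$, these symmetries, a limit and a change of sign produce a solution with a positive interior maximum. This is impossible by \eqref{e:sigma}.
\end{proof}

\section{Edges}\label{s:edges}

\subsection{Definition and compactness}
In this section and the next, balls and distances in $\RR^{n+1}$ are Euclidean, and $P_0=\RR^k\times\{0\}$. Consider pairs consisting of a Radon measure on $B_1$ and a relatively closed subset of $B_1$. Fix a metric $\mathbf d$ on such pairs that induces weak convergence of the measures and local Hausdorff convergence of the sets. We regard $(\bC,P)$ as such a pair. For a varifold $V$ and a set $K$, let $(V,K)_{z,r}$ be the pair obtained by rescaling under $x\mapsto(x-z)/r$ and restricting to $B_1$.

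\begin{definition}[Edges]\label{d:edge}
Let $g$ be a smooth metric on $\overline B_6$. An \emph{$(\eta,\Lambda)$-edge} for $g$ consists of a $g$-stationary integral $n$-varifold $V$ in $B_6$ and a relatively closed set $K\subset\supp V$ such that:
\begin{enumerate}
\item[(E1)] $\|g-\geu\|_{C^3}\leq\eta$ and $\|V\|(B_6)\leq7^n\omega_n\Lambda$;
\item[(E2)] $\dist(z,P_0)\leq\eta$ for $z\in K$, and $\dist(y,K)\leq\eta$ for $y\in P_0\cap B_5$;
\item[(E3)] for all $z\in K\cap B_3$ and $0<r\leq3$ there is $\bC\in\cC_\Lambda$, with axis $P$, such that $\mathbf d((V,K)_{z,r},(\bC,P))\leq\eta$.
\end{enumerate}
We write $\Sigma=\supp V$ and $d_K=\dist(\cdot,K)$. When $\Lambda$ is fixed we speak of $\eta$-edges.
\end{definition}

\begin{lemma}[Compactness]\label{l:compact}
\begin{enumerate}
\item The set of metrics admitting an $(\eta,\Lambda)$-edge is closed in $C^\infty$.
\item Let $(V_j,K_j)$ be $\eta_j$-edges, $\eta_j\to0$, $z_j\in K_j\cap B_3$ and $r_j\to0$. Along a subsequence, the rescalings by $x\mapsto(x-z_j)/r_j$ converge in $\RR^{n+1}$ to $(\bC,P)$ for some $\bC\in\cC_\Lambda$. Away from $P$ the convergence is $C^{2,\alpha}$, with one sheet.
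\item There are $\eta_0,c_0,C_0>0$, depending on $n$ and $\Lambda$, with the following property. For an $\eta_0$-edge and $x\in\Sigma\cap B_1\setminus K$, the set $\Sigma\cap B_{c_0d_K(x)}(x)$ is a single smooth graph over $T_x\Sigma$, with $|A|\leq C_0/d_K(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pass to subsequential limits of the varifolds and of the closed sets. Conditions (E1)--(E3) pass to the limit, since $\cC_\Lambda$ is compact. For (2), apply (E3) at the radii $Lr_j$ for each $L$, take a diagonal subsequence, and use Allard's theorem and Schauder estimates. For (3), apply (E3) at a point of $K$ nearest to $x$, with radius $\frac32d_K(x)$, and use Allard's theorem.
\end{proof}

The cylinder in (E3) may drift with the point and the scale, and its exponent $\sigma$ may drift with it. The next lemma provides a weight that follows this drift.

\begin{lemma}[Adapted weights]\label{l:weight}
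Let $(V_j,K_j)$ be $\eta_j$-edges with $\eta_j\to0$. There are functions $\cW_j:(K_j\cap B_3)\times(0,\infty)\to[1,\infty)$, with $\cW_j(z,r)\leq r^{-5/2}$ for $r\leq1$, that have the following property. Suppose that $r_j\leq\eta_j$ and that the rescalings at $(z_j,r_j)$ converge to $(\bC,P)$. If $z_j'\in K_j\cap B_3$, $|z_j'-z_j|=O(r_j)$ and $r_j'/r_j\to t\in(0,\infty)$, then
\[
\cW_j(z_j',r_j')/\cW_j(z_j,r_j)\to t^{\sigma(\bC)}.
\]
\end{lemma}

\begin{proof}
For $2^{-i-1}<r\leq2^{-i}$, let $s_j(z,r)$ be the value of $\sigma$ on a cylinder given by (E3) at $(z,2^{-i})$. In the situation of the statement, $s_j(z_j',r_j')\to\sigma(\bC)$. The same reasoning and Lemma \ref{l:compact}(2) show that, for each fixed $L$,
\[
o_j(L):=\sup\{|s_j(z,r)-s_j(z',r)|:\ r\leq\sqrt{\eta_j},\ |z-z'|\leq Lr\}\to0.
\]
Choose $\eps_j\to0$ so slowly that $o_j(3/\eps_j)\to0$, and set
\[
\tilde s_j(z,r)=\inf_{z'\in K_j\cap B_3}\Big(s_j(z',r)+\eps_j\frac{|z-z'|}r\Big).
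\]
This function takes values in $[-5/2,0]$ and is $(\eps_j/r)$-Lipschitz in $z$. For $r\leq\sqrt{\eta_j}$ it differs from $s_j$ by at most $o_j(3/\eps_j)$. Define $\cW_j=1$ for $r\geq1$, and
\[
\cW_j(z,r)=\exp\Big(-\int_r^1\tilde s_j(z,s)\frac{ds}s\Big)\qquad\text{for }r\leq1.
\]
Then $|\log\cW_j(z,r)-\log\cW_j(z',r)|\leq\eps_j|z-z'|/r$. Moreover $\cW_j(z_j,r_j')/\cW_j(z_j,r_j)\to t^{\sigma(\bC)}$. Together these give the claim.
\end{proof}

\subsection{Edges in singular sets}
Fix a finite atlas of $M$. Let $\mathcal F$ be the countable set of pairs $(\Psi,t)$, where $t>0$ is rational and $\Psi:\overline B_6\to M$ is an embedding that is affine, with rational coefficients, in one of the charts.

\begin{proposition}[Singular curves produce edges]\label{p:find}
Let $\Sigma$ be a locally stable minimal hypersurface in an open subset of $(M,g)$. Suppose that $S\subset\Sing\Sigma$ is a nonempty $k$-dimensional $C^1$ submanifold, or that $k=1$ and $S$ is a compact connected set with more than one point. Then there is $\Lambda\in\mathbb N$ such that, for every $\eta>0$, the metric $t^{-2}\Psi^*g$ admits an $(\eta,\Lambda)$-edge for some $(\Psi,t)\in\mathcal F$.
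\end{proposition}

\begin{proof}
The density of $\Sigma$ is upper semicontinuous, so its restriction to $S$ is continuous at some $p\in S$. Let $\theta$ be the density at $p$, and fix an integer $\Lambda>\theta$. We work in a chart at $p$, changed linearly so that $g(p)=\geu$.

\emph{Step 1: blow-ups are cylinders.} Let $z_j\in S$, $z_j\to p$ and $r_j\to0$. By Theorem \ref{t:SS} we may assume that $(\Sigma-z_j)/r_j\to V$ and $(S-z_j)/r_j\to S_\infty\ni0$. By monotonicity and the choice of $p$, all area ratios of $V$ centered at points of $S_\infty$ equal $\theta$. So $V$ is a cone about each of these points, and it is invariant under $P:=\operatorname{span}S_\infty$.

The origin is a singular point of $\supp V$, by Theorem \ref{t:SS}. Hence $P\subset\Sing\supp V$ and $\dim P\leq k$. If $S$ is a submanifold, then $S_\infty=T_pS$. If $S$ is a continuum, then $S_\infty$ meets every sphere about the origin. In both cases $\dim P=k$. By the constancy theorem, $V=m|\bC|$ with $\bC\in\cC_\Lambda$ and $1\leq m\leq\Lambda$.

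The compact sets $\{m|\bC|:\bC\in\cC_\Lambda\}$ are disjoint for different $m$. So for $z\in S$ near $p$ and $r\leq r_0$ small, $(\Sigma-z)/r$ determines a multiplicity $m(z,r)$, which is locally constant. Theorem \ref{t:Ilm}(2) gives $m(p,r)=1$. Thus $m(z,r_0)=1$ for $z$ close to $p$, and then $m(z,r)=1$ for all $r\leq r_0$. Therefore $V=|\bC|$.

\emph{Step 2: the axis is filled.} We claim that there are $p_j\in S$ with $p_j\to p$, and rational $t_j\to0$, such that $S_\infty=P$ whenever $|z_j-p_j|\leq10t_j$ and $r_j\leq10t_j$. For a submanifold, take $p_j=p$.

Let $S$ be a continuum. By Step 1, for $z\in S$ near $p$ and small $r$ there is a line $\ell_{z,r}$ through $z$ such that $S\cap B_{2r}(z)$ lies within $o(r)$ of it. We take it parallel to the axis of a nearest cylinder. Then lines at comparable scales and nearby points make an angle $o(1)$.

Say that $S$ \emph{crosses} $(z,r)$ if $S\cap B_{2r}(z)$ contains a continuum whose projection to $\ell_{z,r}$ covers the segment of radius $r$ about $z$. Recall that if a real continuous function on a continuum has image containing $[a,b]$, then some subcontinuum has image exactly $[a,b]$. It follows that crossing $(z,r)$ implies crossing $(z,r')$ for $r/4\leq r'\leq r/2$, and so for all $r'\leq r/2$.

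For large $j$, the set $S\cap\overline B_{1/j}(p)$ contains a continuum joining $p$ to $\partial B_{1/j}(p)$. Its projection to $\ell_{p,1/j}$ covers a segment of length $(1-o(1))/j$ that starts at $p$. Let $p_j$ be a point of this continuum over the midpoint of the segment. Then $S$ crosses $(z,\frac1{10j})$ for every $z\in S\cap B_{1/(10j)}(p_j)$. The claim follows with $t_j=j^{-2}$.

\emph{Step 3.} After passing to a subsequence and rotating the coordinates, the blow-up at $(p_j,t_j)$ has axis $P_0$. Choose $(\Psi_j,t_j)\in\mathcal F$ such that, in our coordinates, $\Psi_j(x)=p_j+t_j(x+o(1))$ on $B_6$. Then $t_j^{-2}\Psi_j^*g\to\geu$ smoothly. By Steps 1 and 2, the pair $(|\Psi_j^{-1}\Sigma|,\Psi_j^{-1}S)$ satisfies (E1)--(E3) for large $j$.
\end{proof}

\section{Comparison of edges and proof of Theorem \ref{t:edge}}\label{s:compare}

Fix $\Lambda$. Let $\zeta(|x|)$ be a smooth radial function with $\zeta(0)=1$, $\zeta'<0$ on $(0,1)$, and $\zeta=0$ on $[1,\infty)$.

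Far from its axis, a cylinder in $\cC_\Lambda$ is nearly flat at unit scale. So by compactness we can fix $R=R(n,\Lambda)\geq10$ with the following property. If $\bC\in\cC_\Lambda$, $\dist(q,P)\geq R/2$ and $\frac14\leq\dist(q,\bC)\leq\frac34$, then
\begin{equation}\label{e:sign}
\partial_\nu\,\zeta(|\cdot-q|)\ \text{ is not identically zero on $\bC$ and does not change sign.}
\end{equation}
Indeed, $(x-q)\cdot\nu(x)$ has a strict sign on $\bC\cap B_1(q)$.

Given an edge, we call a point $q\in B_{1/3}$ \emph{well placed at scale $\rho$} if
\[
\tfrac12R\rho\leq d_K(q)\leq2R\rho,\qquad\tfrac14\rho\leq\dist(q,\Sigma)\leq\tfrac34\rho.
\]
Finally, set $\chi(x)=\exp(-1/(1-|x|))$ on $B_1$.

\subsection{Bumps are visible from outside}

\begin{proposition}[Comparison of edges]\label{p:compare}
There is $\tau=\tau(n,\Lambda)\in(0,1)$ with the following property. Let $0<\rho\leq\tau$. Let $(V,K)$ and $(V',K')$ be $\tau$-edges for $g$ and $e^{2f}g$, where
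\[
f(x)=\sum_{q\in T}a_q\,\zeta(|x-q|/\rho),\qquad a:=\max_{q\in T}|a_q|>0.
\]
Suppose that the points of $T$ are well placed at scale $\rho$ for $(V,K)$ and have mutual distances at least $\rho/\tau$. Then there is $x\in\Sigma\cap B_1$ with
\[
d_K(x)\geq\tau(1-|x|)^2\qquad\text{and}\qquad\chi(x)\dist(x,\Sigma')\geq a\rho^4.
\]
\end{proposition}

\begin{proof}
Suppose that the statement fails along a sequence $\tau_j\to0$. We omit the index $j$ and pass to subsequences freely. Let $\cW$ be the weight of Lemma \ref{l:weight} for $(V,K)$. For $x\in B_1$ choose a nearest point $z(x)\in K$, which lies in $B_3$. Set
\[
u(x)=\min\{\dist(x,\Sigma'),d_K(x)\},
\]
and define
\[
D=\sup_{x\in\Sigma\cap B_1\setminus K}\frac{\chi(x)\,u(x)}{\cW(z(x),d_K(x))},\qquad E=\max_{q\in T}\frac{|a_q|\,\rho}{\cW(z(q),\rho)}.
\]
Then $D\leq2$ and $E\geq a\rho^{7/2}$. Also $a\leq C\tau$, by (E1) for the two metrics.

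\emph{Step 1: the choice of a center $z$, a scale $r$ and an amplitude $\lambda$.} There are two cases.

Case A: $D/E\to\infty$. Choose $x_*$ at which the quotient defining $D$ is at least $D/2$. Where $d_K(x)\geq\tau(1-|x|)^2$, that quotient is less than $a\rho^4\leq E$, because the conclusion fails. Hence $d_K(x_*)<\tau(1-|x_*|)^2$. Set
\[
z=z(x_*),\qquad r=d_K(x_*),\qquad\lambda=D\,\cW(z,r)/\chi(x_*).
\]
Then $\lambda/2\leq u(x_*)\leq r$. For each fixed $L$, the ball $B_{Lr}(z)$ eventually lies in $B_1$. On this ball $\chi/\chi(x_*)\to1$, since $|\nabla\log\chi|=(1-|x|)^{-2}$.

Case B: $D\leq CE$. Let $q_*$ attain the maximum in $E$, and set
\[
z=z(q_*),\qquad r=\rho,\qquad\lambda=|a_{q_*}|\rho.
\]
Here $\chi\geq e^{-2}$ on $B_{Lr}(z)$ for large $j$.

In both cases $r\leq\tau$ and $\lambda\leq2r$. Rescale by $x\mapsto(x-z)/r$, so that $(V,K)$ converges to some $(\bC,P)$. By Lemma \ref{l:weight}, if the rescalings of points $x\in\Sigma$ converge to $y\in\bC\setminus P$, then
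\begin{equation}\label{e:bound}
\limsup u(x)/\lambda\leq C\dist(y,P)^{\sigma},\qquad\sigma=\sigma(\bC)<0,
\end{equation}
with $C$ independent of $y$.

\emph{Step 2: $(V',K')$ has the same limit.} Let $z'\in K'$ be nearest to $z$, and let $d=|z-z'|$. By (E2), $d\leq2\tau$. Let $S$ be the limit of the rescalings of $\Sigma'$. If $d/r$ is bounded, Lemma \ref{l:compact}(2) gives $S=e+\bC'$ with $e\in\RR^{n+1}$ and $\bC'\in\cC_\Lambda$. If $d/r\to\infty$, apply that lemma at $(z',d)$. The point $z$ stays at distance one from the limiting axis, so $S$ is a hyperplane or is empty.

By \eqref{e:bound} and $\lambda\leq2r$, for each $y\in\bC\setminus P$ we have $\dist(ty,S)\to0$ as $t\to\infty$. Thus $S$ is nonempty and its blow-down contains $\bC$. This excludes a hyperplane and gives $\bC'=\bC$. Moreover $\dist(ty,e+\bC)\to|e\cdot\nu(y)|$, so $e$ is everywhere tangent to $\bC$. Since $C$ has an isolated singularity, $e\in P$. Hence the rescalings of $(V',K')$ also converge to $(\bC,P)$.

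\emph{Step 3: linearization.} Over compact subsets of $\bC\setminus P$, the rescalings of $\Sigma$ and $\Sigma'$ are graphs of functions $w$ and $w'$ that tend to zero in $C^{2,\alpha}$. Set $v_j=(r/\lambda)(w'-w)$. By \eqref{e:bound}, $\limsup|v_j|\leq C\dist(\cdot,P)^\sigma$ locally uniformly.

By \eqref{e:conf}, $H_g(\Sigma)=0$ and $H_g(\Sigma')=-n\,\partial_{\nu'}f$. Subtracting these equations gives
\[
\cL_jv_j=F_j:=n\frac r\lambda\,\partial_{\nu'}\tilde f,\qquad\tilde f(y)=f(z+ry),
\]
where the coefficients of the linear operators $\cL_j$ converge locally uniformly to those of $\cL_\bC$.

The bump centered at $q$ is supported where $d_K$ is comparable to $\rho$. So it can meet the graph over a fixed compact subset of $\bC\setminus P$ only if $\rho$ is comparable to $r$ and $|z(q)-z|=O(r)$. On the support of such a bump, Lemma \ref{l:weight} gives
\[
|F_j|\leq C|a_q|\rho/\lambda\leq CE\,\cW(z,r)/\lambda.
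\]

In Case A the right side is at most $CE/D$, which tends to zero. By elliptic estimates, $v_j$ converges in $C^1_{\rm loc}$ to a solution of $\cL_\bC v=0$ with $|v|\leq C\dist(\cdot,P)^\sigma$. Since $u(x_*)\geq\lambda/2$, we have $v\neq0$. This contradicts Lemma \ref{l:liouville}.

In Case B only the bump at $q_*$ remains in the limit, because the other centers are at distance at least $\rho/\tau$. So $v_j$ converges to a function with the same bound that solves
\[
\cL_\bC v=\pm n\,\partial_\nu\,\zeta(|\cdot-q_\infty|),
\]
where $q_\infty$ is the limit of the rescalings of $q_*$. By \eqref{e:sign}, this also contradicts Lemma \ref{l:liouville}.
\end{proof}

\subsection{Proof of Theorem \ref{t:edge}}
Let $\tau$ be as in Proposition \ref{p:compare}. Choose $\eta\leq\min\{\eta_0,\tau/100\}$ so small that (E3) has the following two consequences, for every $\eta$-edge, $z\in K\cap B_{1/4}$ and $r\leq1$.
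\begin{enumerate}
\item[(a)] There are $z_\pm\in K\cap B_{r/2}(z)$ with $|z_+-z_-|\geq3r/4$.
\item[(b)] For small $\rho$, the ball $B_{2R\rho}(z)$ contains a ball of radius $\rho/20$ all of whose points are well placed at scale $\rho$.
\end{enumerate}
For (b), note that on a cylinder one can start at distance $R\rho$ from the axis and move a distance $\rho/2$ along the normal.

Fix $g$ and an integer $m\geq4$. Constants may now depend on $g$ and $m$, but not on the small parameter $\rho$. Let
\[
I=\{q\in\tfrac\rho{10n}\mathbb Z^{n+1}\cap B_{1/3}:\ \dist(q,P_0)\leq\tau/50\},\qquad N=\lceil\rho^{-n-2}\rceil.
\]
Then $|I|\leq C\rho^{-n-1}$. For $c\in\{1,\dots,N\}^I$, define
\[
f_c(x)=\frac{\rho^m}N\sum_{q\in I}c_q\,\zeta(|x-q|/\rho).
\]
The supports have bounded overlap, so $\|f_c\|_{C^{m-1}}\leq C\rho$. Since $m$ is arbitrary, it suffices to show that, for small $\rho$, some $e^{2f_c}g$ admits no $\eta$-edge. Suppose instead that each of these metrics admits an $\eta$-edge $(V_c,K_c)$. We attach two pieces of data to each $c$.

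\emph{The test points.} Start from a ball of radius $1/8$ centered at a point of $K_c\cap\overline B_\eta$. Apply (a) $i$ times, dividing the radius by $4$ each time. This gives $2^i$ points of $K_c\cap B_{1/4}$ with mutual distances at least $4^{-i}/8$. Take $4^{-i}$ comparable to $\rho^{1/2}$ and apply (b) at these points. We obtain a set $T_c\subset I$ of exactly $\ell:=\lceil\rho^{-1/5}\rceil$ well placed points, with mutual distances at least $\rho/\tau$.

\emph{The outer record.} Put $\theta=|\log\rho|^{-2}$, $s=\theta^3$ and $\delta=\rho^{m+4}/(2N)$. For small $\rho$ we have $\delta\geq\rho^{m+n+7}$. Let
\[
O_c=\{x\in\Sigma_c\cap B_1:\ d_{K_c}(x)\geq\tau(1-|x|)^2,\ 1-|x|\geq\theta\}.
\]
Every $x\in O_c$ is at distance at least $\tau/50$ from $\supp f_c$. Otherwise $|x|\leq1/2$, and (E2) would give $d_{K_c}(x)<\tau/4$. Thus $\Sigma_c$ is minimal for the \emph{fixed} smooth metric $g$ in $B_{\tau/50}(x)$. Also $d_{K_c}(x)\geq\tau\theta^2\gg s$.

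Cover $B_1$ by a grid of $O(s^{-n-1})$ cubes of side $s$. Suppose that a cube $Q$ meets $O_c$. By Lemma \ref{l:compact}(3), there is a function $w$ on a face of $Q$ whose graph lies in $\Sigma_c$ and contains $\Sigma_c\cap Q$, and which has bounded gradient. Interior estimates show that, after rescaling $Q$ to unit size, $\|w\|_{C^p}\leq C_p$ for every $p$, uniformly in $c$ and $\rho$. Fix $p=20n(m+n+7)$.

A bounded subset of $C^p([0,1]^n)$ can be covered by $\exp(C\delta^{-n/p}|\log\delta|)$ sets of diameter at most $\delta$ in the supremum norm. To see this, round off the Taylor coefficients on a grid of mesh comparable to $\delta^{1/p}$. For each cube, we record whether it meets $O_c$ and, if so, the face used and a set of this covering that contains the rescaled $w$. The number of possible records is at most
\[
\exp\big(Cs^{-n-1}\rho^{-1/20}|\log\rho|\big)\leq\exp(\rho^{-1/10}).
\]
If $c$ and $c'$ have the same record, then
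\begin{equation}\label{e:close}
\dist(x,\Sigma_{c'})\leq\delta\qquad\text{for all }x\in O_c.
\end{equation}

\emph{Counting.} Label each $c$ by its outer record, the set $T_c$, and the restriction of $c$ to $I\setminus T_c$. Since $|I|/N\leq C\rho\leq e^{-1}$, the number of labels is at most
\[
\exp(\rho^{-1/10})\,|I|^\ell N^{|I|-\ell}\leq\exp(\rho^{-1/10}-\ell)\,N^{|I|}<N^{|I|}.
\]
Hence two different vectors $c,c'$ have the same label. They differ only on $T_c$. So Proposition \ref{p:compare} applies to their edges, with $f=f_{c'}-f_c$ and $a\geq\rho^m/N$. It gives $x\in\Sigma_c\cap B_1$ with
\[
d_{K_c}(x)\geq\tau(1-|x|)^2,\qquad\chi(x)\dist(x,\Sigma_{c'})\geq2\delta.
\]
If $1-|x|\geq\theta$, this contradicts \eqref{e:close}. If $1-|x|<\theta$, then $\chi(x)\leq\exp(-|\log\rho|^2)$ and $\dist(x,\Sigma_{c'})\leq2$. This contradicts $\delta\geq\rho^{m+n+7}$. \qed

\section{Proof of Theorems \ref{t:one}, \ref{t:curves} and \ref{t:all}}\label{s:final}

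\subsection{Proof of Theorems \ref{t:curves} and \ref{t:all}}
For each integer $\Lambda\geq2$, let $\eta(\Lambda)$ be given by Theorem \ref{t:edge}. For $(\Psi,t)\in\mathcal F$, consider the set of $g\in\Met(M)$ such that $t^{-2}\Psi^*g$ admits an $(\eta(\Lambda),\Lambda)$-edge. This set is closed by Lemma \ref{l:compact}(1), and it has empty interior by Theorem \ref{t:edge}. Let $\cG$ be the complement of the union of these countably many sets. It is residual, and Proposition \ref{p:find} gives Theorem \ref{t:all}.

When $n=8$, the same proposition shows that $\Sing\Sigma$ contains no continuum with more than one point. A locally compact metric space with this property is totally disconnected. This proves Theorem \ref{t:curves}. \qed

\subsection{Smoothing procedure}
We call a geodesic ball $B$ \emph{small} if it is convex and carries a smooth function $\psi>0$ with
\begin{equation}\label{e:psi}
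n\nabla^2\psi>(\sup_B|\Ric|)\,\psi\,g\qquad\text{on }\overline B.
\end{equation}
All balls of sufficiently small radius are small: take $\psi=1+C\dist(\cdot,p)^2$, where $p$ is the center and $C$ is large.

By \eqref{e:psi}, $B$ contains no nonzero stationary varifold with compact support. Every union of components of the regular part of a minimal hypersurface is stationary, by cutting off near the singular set. Hence, for a minimal hypersurface in an open set $U\subset B$,
\begin{equation}\label{e:exit}
\text{no component of its regular part is relatively compact in }U.
\end{equation}

The next proof uses the constrained minimization of \cite[Proposition 1.13]{CLS}. Its last step is the gluing of \cite[Proposition 4.1]{CLS}.

\begin{proposition}[Local smoothing]\label{p:smooth}
Let $n+1\leq11$. Let $\Sigma=\partial\Omega$ be a minimal hypersurface in a small ball $B$, with $\Omega$ inner homotopy minimizing. Let $D\Subset B$ be open with $\partial D\cap\Sing\Sigma=\emptyset$. Then there are $f_j\in C_c^\infty(D)$ tending to zero in $C^\infty$, and $e^{2f_j}g$-minimal hypersurfaces $\Sigma_j$, such that:
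\begin{enumerate}
\item $\Sigma_j$ is smooth in $D$ and agrees with $\Sigma$ outside a compact subset of $D$;
\item $\cH^n(\Sigma_j\cap D)\to\cH^n(\Sigma\cap D)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\Sing\Sigma\cap D\neq\emptyset$. Choose open sets
\[
\Sing\Sigma\cap D\subset D_3\Subset D_2\Subset D_1\Subset D_0\Subset D.
\]
Choose $h\in C_c^\infty(D_0\setminus\overline D_2)$ with $h\geq0$ and $h=1$ near $\partial D_1$. By \eqref{e:exit}, every component of $\Reg\Sigma\cap D_0$ that meets $\overline D_2$ also meets $\partial D_1$.

\emph{Step 1: strict minimality.} Take $\varphi\in C_c^\infty(D)$ with $\varphi\geq0$, $\varphi=0$ on $\Sigma$, and $\varphi>0$ on $\overline D_0\setminus\Sigma$. Replace $g$ by $e^{2s\varphi}g$, with $s>0$ small. Then $\Sigma$ is still minimal and \eqref{e:psi} still holds. By a diagonal argument, it suffices to obtain the conclusion for each such metric.

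For $\eps\geq0$, let $\cA_\eps$ be the set of endpoints $\Omega_1$ of inner homotopies with $\Omega\setminus\Omega_1\subset\overline D_0$ and $\Per(\Omega_t)\leq\Per(\Omega)+\eps$ for all $t$. We claim that $\cA_0=\{\Omega\}$.

Let $E\in\cA_0$. The old perimeter is at most the new one, and the two agree on $\Omega$. Homotopy minimality for the old metric therefore shows that they agree on $E$. So $\varphi=0$ almost everywhere on $\partial^*E$, and the boundary of $\Omega\setminus E$ lies in $\Sigma\cap\overline D_0$. By the constancy theorem and \eqref{e:exit}, this boundary is empty. The claim follows.

Parametrize the homotopies by volume. The Arzel\`a--Ascoli theorem then shows that $\cA_\eps$ is compact in $L^1$, and that
\begin{equation}\label{e:shrink}
\sup_{E\in\cA_\eps}|\Omega\setminus E|\to0\qquad\text{as }\eps\to0.
\end{equation}

\emph{Step 2: a nested family.} Fix a small $\eps>0$. Let
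\[
J_t(E)=\Per(E)+t\int_Eh,\qquad t_\eps=\eps\Big/\Big(4\int h\Big).
\]
Let $F$ minimize $J_{t_\eps}$ in $\cA_\eps$. Then $\Per(F)\leq\Per(\Omega)+\eps/4$.

There is $\delta>0$ such that $F$ also minimizes $J_{t_\eps}$ among all $E\subset F$ with $\Omega\setminus E\subset\overline D_0$ and $|F\setminus E|\leq\delta$. Indeed, a better competitor would have $\Per(E)\leq\Per(\Omega)+\eps/2$. By Lemma \ref{l:interp} it would belong to $\cA_\eps$.

For $0<t<t_\eps$, let $E_t$ be a minimizer of $J_t$ among sets $F\subset E\subset\Omega$, chosen with largest volume. Set $E_0=\Omega$. We use the inequality
\[
\Per(E\cup E')+\Per(E\cap E')\leq\Per(E)+\Per(E')
\]
three times. First, for $t<t'$ it shows that $E_t\cup E_{t'}$ minimizes $J_t$, so $E_{t'}\subset E_t$. Second, for $t>0$ it gives
\begin{equation}\label{e:min}
J_t(E_t)\leq J_t(E)\quad\text{whenever }E\subset\Omega,\ \ \Omega\setminus E\subset\overline D_0,\ \ |F\setminus E|\leq\delta.
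\end{equation}
Indeed, $J_t(E\cap F)\geq J_t(F)$ by the minimality of $F$ and $t<t_\eps$. Hence $J_t(E)\geq J_t(E\cup F)\geq J_t(E_t)$.

Third, $\Omega$ minimizes perimeter near each regular point of $\Sigma$. There, intersecting a competitor with $\Omega$ does not increase $J_t$. So $E_t$ is an unconstrained local minimizer of $J_t$ in $D_0\setminus\Sing\Sigma$.

Let $S_t$ be the support of $\partial E_t$ in $D_0$. It is smooth outside a closed set of dimension at most $n-7$, and it has mean curvature $-th$. Comparison with $E_t\setminus B_r$ in \eqref{e:min} bounds its area in small balls $B_r$ by $Cr^n$. So the singular set does not contribute to the first variation, and $S_t$ is a minimal hypersurface near $\overline D_2$.

By \eqref{e:shrink} and $\Per(E_t)\leq\Per(\Omega)+\eps/4$, the $S_t$ converge to $\Sigma$ as varifolds when $\eps\to0$, uniformly in $t$. By Allard's theorem the convergence is smooth, with one sheet, on compact subsets of $D_0\setminus\Sing\Sigma$.

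\emph{Step 3: the leaves are disjoint.} Choose a relatively compact open set $Z\subset\Reg\Sigma\cap D_0$ that contains $\Sigma\cap\overline D_2\setminus D_3$ and has finitely many components, each meeting $\partial D_1$. For small $\eps$, write $S_t$ over a neighborhood of $\overline Z$ as the graph of $u_t$, measured along the inner normal.

For $0\leq t<t'$, the function $w=u_{t'}-u_t$ is nonnegative. It satisfies a uniformly elliptic linear equation $\cL w=-(t'-t)h$, with bounded coefficients and with $h$ evaluated on one of the graphs. A barrier where $h=1$, followed by the weak Harnack inequality, gives
\begin{equation}\label{e:gap}
w\geq c(t'-t)\qquad\text{on }Z.
\end{equation}

Suppose that $S_t$ and $S_{t'}$ meet in $D_2$ at a point that is regular for both. They are ordered, so by the maximum principle they share a component of $(\Reg S_t\cap D_2)\setminus\Sing S_{t'}$. Removing $\Sing S_{t'}$ does not disconnect any component of $\Reg S_t\cap D_2$. By \eqref{e:exit}, the shared component therefore reaches $D_2\setminus\overline D_3$, contrary to \eqref{e:gap}.

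So the intersection lies in the singular sets, and Theorem \ref{t:Ilm}(1) shows that $S_t\cap S_{t'}\cap D_2=\emptyset$. In particular, for $t>0$, the set $S_t\cap D_2$ lies in the interior of $\Omega$. By \eqref{e:min}, it is a locally minimizing boundary.

\emph{Step 4: the leaves separate linearly.} We claim that, for $0<t<t'$,
\begin{equation}\label{e:lip}
\dist(S_t\cap D_3,S_{t'}\cap D_3)\geq c(t'-t).
\end{equation}
Let $\tilde d$ be the distance of the metric $\psi^{-2}g$. Minimize $\tilde d(x,y)$ over $x\in S_t\cap\overline D_3$ and $y\in S_{t'}\cap\overline D_2$. The minimum is positive. It is small when $\eps$ is small, so $y\in D_2$. If $x\in\partial D_3$, the claim follows from \eqref{e:gap}.

Suppose that $x\in D_3$. At $x$ and at $y$, the respective minimizing boundary is touched by a ball from one side, so both points are regular. Consider the level sets of the $\tilde d$-distance from $S_t$ along the minimizing geodesic from $x$ to $y$. They are smooth near the interior of this geodesic, and they move with normal speed $\psi$ in the metric $g$. Their mean curvature, with respect to the direction of motion $\nu$, starts at zero and satisfies
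\[
\partial_sH=-\operatorname{tr}_{\nu^\perp}\nabla^2\psi+H\,\partial_\nu\psi-(|A|^2+\Ric(\nu,\nu))\psi<H\,\partial_\nu\psi,
\]
by \eqref{e:psi}. Hence $H<0$ at the midpoint. The same holds for the level sets of the distance from $S_{t'}$. But the sum of the two distance functions has a local minimum at the midpoint, so the sum of the two mean curvatures there is nonnegative. This contradiction proves \eqref{e:lip}.

\emph{Step 5: a smooth leaf.} For small $\eps$, all the sets $\Sing S_t\cap D_2$ lie in one compact set $Y\subset D_3$. Fix $t_0\in(0,t_\eps)$. As $t\searrow t_0$, the $S_t$ converge in $D_2$ to a locally minimizing boundary $S_*$. It is contained in $\overline{E_{t_0}}$, so it lies in the interior of $\Omega$.

Choose an open neighborhood $N$ of $S_*\cap Y$ with $N\subset D_3\cap\Omega$ and $|N|\leq\delta$. By \eqref{e:min}, each $E_t$ minimizes perimeter in $N$. If $t_1>t_0$ is close to $t_0$, the sets $\Sing S_t\cap D_2$ for $t\in(t_0,t_1)$ lie in one compact subset of $N$. By \eqref{e:lip} and Theorem \ref{t:CMSW}, some $S_t$ is smooth in $D_2$.

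\emph{Step 6: gluing.} Over $\Sigma\cap\overline D_2\setminus D_3$, this leaf is the graph of a function that tends to zero in $C^\infty$ as $\eps\to0$. Cut off this function in $D_2\setminus\overline D_3$. We obtain a hypersurface $\Sigma'$ that is smooth in $D$, equals $S_t$ in $D_3$, and equals $\Sigma$ outside $D_2$. Its mean curvature $H$ is supported in a fixed compact subset of $D_2\setminus\overline D_3$ and tends to zero in $C^\infty$.

In a tubular neighborhood of fixed width of this part of $\Sigma'$, let $\pi$ be the projection and $d$ the signed distance. Set $f=-\frac1n(H\circ\pi)\,d\,\xi(d)$, where $\xi$ is a fixed cutoff equal to one near zero. By \eqref{e:conf}, $\Sigma'$ is minimal for $e^{2f}g$. As $\eps\to0$, we have $f\to0$ in $C^\infty$, and the areas converge.
\end{proof}

\subsection{Proof of Theorem \ref{t:one}}
The set $\cG$ of Theorem \ref{t:curves} is dense, so it suffices to perturb a metric $g\in\cG$. Let $\Sigma$ be given by Theorem \ref{t:CLS}. It has finite index, so it is locally stable. Thus $\Sing\Sigma$ is compact and totally disconnected, and it has a basis of compact open subsets. Choose $x_0\in M$ with $\hnm(\Sigma)\subset\{x_0\}$.

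Each $p\in\Sing\Sigma\setminus\{x_0\}$ is the center of a small ball $B_p$, of radius at most $\dist(p,x_0)/4$, in which one side of $\Sigma$ is inner homotopy minimizing. Partition $\Sing\Sigma\setminus\{x_0\}$ into countably many compact, relatively open sets $Z_i$, each contained in one of these balls and accumulating only at $x_0$. Then choose disjoint open sets $D_i\supset Z_i$, each compactly contained in the corresponding ball, with $\overline D_i\cap\Sing\Sigma=Z_i$. They accumulate only at $x_0$, and $\operatorname{diam}D_i\leq\dist(D_i,x_0)$.

Fix $m\in\mathbb N$ and $\eps>0$. Apply Proposition \ref{p:smooth} in each $D_i$. We choose the conformal factor $f_i\in C_c^\infty(D_i)$ with $\|f_i\|_{C^{m+i}}\leq2^{-i}\eps$, and we arrange that the area in $D_i$ changes by at most $2^{-i}\dist(D_i,x_0)^8$. Then $f=\sum_if_i$ is smooth and $\|f\|_{C^m}\leq\eps$.

Let $\Sigma'$ be the closure of the hypersurface obtained by making all these replacements. Away from $x_0$ it is smooth, embedded, and minimal for $e^{2f}g$. If $D_i$ meets $B_r(x_0)$, then $D_i\subset B_{2r}(x_0)$. Hence
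\[
\cH^8(\Sigma'\cap B_r(x_0))\leq\cH^8(\Sigma\cap B_{2r}(x_0))+r^8\leq Cr^8.
\]
So $\Sigma'$ has finite area and is stationary across $x_0$. It is a closed minimal hypersurface for $e^{2f}g$ with $\Sing\Sigma'\subset\{x_0\}$. Since $m$ and $\eps$ were arbitrary, the theorem follows. \qed

\end{document}
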